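\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}\par\smallskip\noindent}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\title{Failure of unique continuation for the Yang--Mills equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Holmgren's uniqueness theorem is false for the Yang--Mills equations on Minkowski space $\R^{1+d}$, for every nonabelian compact gauge algebra and every $d\ge2$, including the physical case $d=3$. We construct smooth non-flat solutions which, for an arbitrarily long time, vanish outside a thin stationary cylindrical shell. As a consequence, the classical timelike tube theorem fails for global finite energy solutions on $\R^{1+3}$. The proof uses fourth order interactions of small high frequency waves to cancel the field that would leak out of the shell.
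\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns unique continuation for nonlinear wave equations. For linear equations with real analytic coefficients the basic result is Holmgren's theorem \cite[Theorem 8.6.5]{Hor}: a solution that vanishes on one side of a noncharacteristic hypersurface vanishes near that hypersurface. For Maxwell's equations it implies that a source-free field cannot be confined behind a timelike hyperplane that it touches, even for a short time. It also implies that the field near a timelike segment determines the field in the causal diamond spanned by the segment. This is the classical counterpart of the timelike tube theorem of quantum field theory \cite{Bor61,Ara63,SW23}.

We ask whether these facts remain true for nonabelian gauge fields. Let $\g$ be the Lie algebra of a compact Lie group. For a connection, that is, a $\g$-valued one-form $A$ on an open subset of Minkowski space $\R^{1+d}$, put
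\[
F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu+[A_\mu,A_\nu],\qquad D_\mu=\p_\mu+[A_\mu,\,\cdot\,].
\]
The Yang--Mills equations are
\begin{equation}\label{YM}
D^\mu F_{\mu\nu}=0,
\end{equation}
and $A$ is called flat where $F=0$.

The curvature of a solution satisfies a linear wave equation whose lower order coefficients are built from $A$. H\"ormander's theorem \cite[Chapter 28]{Hor} therefore gives unique continuation across strongly pseudoconvex hypersurfaces, but timelike hyperplanes are not of this kind. Pseudoconvexity can be dropped when the coefficients are analytic in time \cite{Tat95,RZ98}, which need not be the case for a smooth solution of \eqref{YM}. For scalar semilinear equations, Laurent and Loyola \cite{LL24,LL26} proved analyticity in time, and then unique continuation, under the geometric control condition.

In the negative direction, Alinhac and Baouendi \cite{AB95} showed that uniqueness across a timelike hyperplane fails for the wave equation with a suitable smooth potential. Their potential is constructed together with the solution, whereas \eqref{YM} has no free coefficient. M\'etivier \cite{Met93} showed, by means of specially designed analytic equations, that Holmgren's theorem has no general nonlinear version. To our knowledge the question has remained open for the Yang--Mills equations. In the physics literature, Holmgren uniqueness is sometimes taken to hold for nonlinear field equations as well, see for example \cite[Section 3.1]{Wit23}.

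Our main result is that a nonabelian gauge field can confine itself. We denote points of $\R^{1+d}$ by $(t,y,z)$, with $y\in\R$ and $z\in\R^{d-1}$.

\begin{thm}[Confined Yang--Mills fields]\label{thm:main}
Let $d\ge2$ and let $\g$ be nonabelian. For any $T>0$ and $0<\varepsilon<1$ there is a $C^\infty$ solution $A$ of \eqref{YM} in
\[
\mathcal O_T=\{(t,y,z)\,;\,|t|+|y|<T\}
\]
with the following properties:
\begin{itemize}
\item[(1)] $A=0$ outside the shell $\{1-\varepsilon\le|z|\le1\}$.
\item[(2)] Every point of $\mathcal O_T$ with $|z|=1$ lies in $\supp F$.
\end{itemize}
\end{thm}

This decides the unique continuation problem for flatness in all dimensions and for all compact gauge groups.

\begin{thm}[Unique continuation across hyperplanes]\label{thm:dich}
Let $d\ge1$, let $S\subset\R^{1+d}$ be a timelike hyperplane and let $p\in S$. The following are equivalent:
\begin{itemize}
\item[(1)] Every smooth solution of \eqref{YM} near $p$ that is flat on one side of $S$ is flat near $p$.
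\item[(2)] The algebra $\g$ is abelian, or $d=1$.
\end{itemize}
\end{thm}

\begin{cor}[Timelike tubes]\label{cor:tube}
If $\g$ is nonabelian, there is a smooth finite energy solution of \eqref{YM} on all of $\R^{1+3}$ that is flat near a timelike segment, but is not flat in the open causal diamond spanned by the segment.
\end{cor}

Corollary \ref{cor:tube} is a statement about classical fields, and it does not affect the quantum timelike tube theorem.

Let us describe the mechanism. Near the edge of the shell we use null coordinates $u,v$ in the $(t,y)$-plane, and we regard the radial coordinate $x$ as an evolution variable. Suppose that a very small field leaks through the edge. We wish to steer its Cauchy data to zero across a thin layer. The only available controls are high frequency waves, of amplitude $\delta$, travelling along the light rays tangent to the edge. Their mean effect is a pair of colour currents $\rho_u,\rho_v$, and in a thin layer the mean field $a_u\,du+a_v\,dv$ approximately satisfies
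\[
\p_x^2a_u=\rho_u,\qquad \p_x^2a_v=\rho_v,\qquad D_v\rho_u=0,\qquad D_u\rho_v=0.
\]
At order $\delta^2$ the currents are constant along light rays, which is far too special. However, when two such currents cross, each rotates the colour of the other. At order $\delta^4$ this changes $(\p_xa_u,\p_xa_v)$ by
\[
(\p_uP,-\p_vP),\qquad P=G(u)H(v)[T_1,T_2],
\]
where $T_1,T_2\in\g$ are the two colours and $G,H$ can be chosen freely. Products of this form are complete, and they produce all changes allowed by the linearized Gauss constraint. The much larger effect at order $\delta^2$ must be prevented from leaking, and we achieve this by arranging copies of the waves in the pattern of a high order finite difference. The new waves leave a far smaller leak of their own, which is removed in the next layer, and so on.

Expanding in the amplitude and using completeness of the resulting products is the method of higher order linearization \cite{KLU18,FO20,LLLS21}. In particular, the use of two conjugate pairs of waves on crossing rays, whose product has no fast oscillation, is taken from \cite[Section 5]{LLLS21}. The profile expansions are those of nonlinear geometric optics \cite{JMR95}; see \cite{Jea02} for gauge theories and \cite{Sal24} for the mean current in the Maxwell--Klein--Gordon system. Waves stacked in layers that accumulate at a hypersurface appear in \cite{AB95}, and reaching new modes through nonlinear interaction is a theme of control theory \cite{AS05}. The correction of errors by oscillations and the iteration with smoothing go back to Nash \cite{Nas54,Nas56}.

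We treat only non-uniqueness at the flat connection, and the time $T$ in Theorem \ref{thm:main} is finite.

Section \ref{sec:prelim} reduces the problem to three variables and constructs asymptotic solutions. In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from a damping result, which is proved in Section \ref{sec:damp}. Theorem \ref{thm:dich} and Corollary \ref{cor:tube} are proved in Section \ref{sec:ucp}.

\section{Preliminaries}\label{sec:prelim}

A nonabelian compact Lie algebra contains $\mathfrak{su}(2)$, so until Section \ref{sec:ucp} we take $\g=\mathfrak{su}(2)$. We fix an orthonormal basis with $[T_r,T_{r+1}]=T_{r+2}$, the indices being taken modulo $3$.

\subsection{The reduced equation}
On $\R^3$ with coordinates $(t,y,x)$, put $u=(t-y)/\sqrt2$ and $v=(t+y)/\sqrt2$. The Minkowski metric is $-2\,du\,dv+dx^2$. Let
\[
Q=\{|u|,|v|\le1\}=\{|t|+|y|\le\sqrt2\},\qquad Q'=\{|u|,|v|\le2\},\qquad \Omega=Q\times[-1,1].
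\]
Fix a real function $\omega\in C_c^\infty(\R)$ and define
\[
Y_\nu(A)=D^\mu F_{\mu\nu}+\omega(x)F_{x\nu}.
\]
If $\omega(x)=(d-2)/(r_0+x)$ on the support of $A$, then $Y(A)=0$ is exactly \eqref{YM} for the rotationally symmetric connection on $\R^{1+d}$ obtained by substituting $x=|z|-r_0$. Every connection satisfies
\begin{equation}\label{noether0}
D^\nu Y_\nu+\omega Y_x=0.
\end{equation}
A gauge transformation $A^U=UAU^{-1}-(dU)U^{-1}$ conjugates both $F$ and $Y$ by $U$.

Below, $\lambda$ is a parameter ranging over an unbounded set of positive numbers. Functions may depend on $\lambda$, constants do not, and assertions are meant for large $\lambda$. A function is \emph{negligible} if each of its derivatives is uniformly $O(\lambda^{-N})$ for every $N$. Functions on a box are always extended by Stein's operator, which is bounded on $W^{k,\infty}$ for all $k$ \cite[Chapter VI]{Ste70}, followed by a fixed cutoff.

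\begin{prop}[Correction of approximate solutions]\label{prop:corr}
Let $\mu=\lambda^{1/2}$ and $N\ge1$. Let $A$ be a connection on $\R^3$ such that, for all multi-indices $\kappa$,
\[
|\p^\kappa A|+|\p^\kappa F|\le C_\kappa\mu^{|\kappa|}\text{ in }\R^3,\qquad |\p^\kappa Y(A)|\le C_\kappa\lambda^{-N}\mu^{|\kappa|}\text{ in }\Omega.
\]
Then there is a smooth connection $A^\sharp$ on $\Omega$ with $Y(A^\sharp)=0$ and
\[
|\p^\kappa(A^\sharp-A)|\le C'_\kappa\lambda^{1-N}\mu^{|\kappa|}.
\]
\end{prop}

\begin{proof}
Let the indices $1,2$ refer to $x,y$, and write $E_i=F_{ti}$ and $B=F_{12}$. Then
\[
Y_t=-(D_1+\omega)E_1-D_2E_2,\quad Y_1=-D_tE_1-D_2B,\quad Y_2=-D_tE_2+(D_1+\omega)B,
\]
and the Bianchi identity reads $D_tB=D_1E_2-D_2E_1$. Let $J$ be the extension of $Y(A)|_\Omega$. Consider the following semilinear symmetric hyperbolic system for $W=(a_1,a_2,e_1,e_2,b)$:
\begin{align*}
D_ta_i&=e_i,\\
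D_te_1+D_2b&=J_1-[a_2,B+b],\\
D_te_2-(D_1+\omega)b&=J_2+[a_1,B+b],\\
D_tb-D_1e_2+D_2e_1&=[a_1,E_2+e_2]-[a_2,E_1+e_1].
\end{align*}
At $t=0$ we take $a_1=a_2=e_2=b=0$. For $e_1$ we take the solution of $(D_1+\omega)e_1=J_t$ that vanishes at $x=0$, multiplied by a cutoff in $x$ equal to $1$ on $[-1,1]$.

Put $\|W\|_k=\sum_{|\kappa|\le k}\mu^{-|\kappa|}\|\p_{x,y}^\kappa W\|_{L^2(\R^2)}$. Initially $\|W\|_k\le C_k\lambda^{-N}$. The energy estimate and Moser's product inequality give
\[
\Big|\frac{d}{dt}\|W\|_k\Big|\le C_k(1+\|W\|_{L^\infty})\|W\|_k+C_k\lambda^{-N},
\]
and Sobolev's inequality gives $\|W\|_{L^\infty}\le C\mu\|W\|_2$. By a continuity argument, the solution exists for $|t|\le2$ and $\|W\|_k\le C_k\lambda^{-N}$ there for all $k$. Using the system for the time derivatives, we get $|\p^\kappa W|\le C_\kappa\lambda^{-N}\mu^{1+|\kappa|}$.

Set $A^\sharp=A+a_1\,dx+a_2\,dy$. The first equation says that $F^\sharp_{ti}=E_i+e_i$. By the last equation and the Bianchi identity, $D_t(F^\sharp_{12}-B-b)=0$, so $F_{12}^\sharp=B+b$. The two middle equations now give $Y_1(A^\sharp)=Y_2(A^\sharp)=0$ in $\Omega$. Hence $D_tY_t(A^\sharp)=0$ in $\Omega$ by \eqref{noether0}. Since $Y_t(A^\sharp)=0$ on $\Omega\cap\{t=0\}$ by the choice of $e_1$, it vanishes in $\Omega$.
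\end{proof}

\subsection{The profile equations}
We put
\[
w=\lambda^{-100},\qquad x=x_0+wX,
\]
where $x_0\in[-1,1]$ may depend on $\lambda$, and we denote $\p_X$ by a prime. In the coordinates $(u,v,X)$, the quantities $\cY_u=w^2Y_u$, $\cY_v=w^2Y_v$ and $\cY_X=wY_x$ are
\begin{equation}\label{scaled}
\begin{aligned}
\cY_u&=w^2D_uF_{uv}+(D_X+w\omega)F_{Xu},\\
\cY_v&=w^2D_vF_{vu}+(D_X+w\omega)F_{Xv},\\
\cY_X&=D_uF_{Xv}+D_vF_{Xu},
\end{aligned}
\end{equation}
and \eqref{noether0} becomes
\begin{equation}\label{noether}
(D_X+w\omega)\cY_X=D_u\cY_v+D_v\cY_u.
\end{equation}
These formulas are symmetric in $u$ and $v$.

We also use functions of an angle $\theta\in\R/2\pi\mathbb Z$. We write $\mean h$ for the mean in $\theta$ and $\widetilde h=h-\mean h$, and $\p_\theta^{-1}$ acts on functions of mean zero. For $1/2\le\sigma<1$, the notation $h=O_\sigma(\epsilon)$ means that
\[
|\p_{u,v}^\kappa\p_X^k\p_\theta^lh|\le C_{\kappa kl}\,\epsilon\,\lambda^{\sigma|\kappa|}\quad\text{for all }\kappa,k,l.
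\]

Oscillations will be placed in disjoint intervals $k<X<k+1$, $k\in\mathbb Z$, called \emph{sheets}. Each of them is designated a $u$-sheet or a $v$-sheet. On a $u$-sheet we use the ansatz
\begin{equation}\label{ansatz}
A_u=a_u,\qquad A_v=a_v+w^4\Psi,\qquad A_X=w^2\Phi,\qquad \theta=u/w^4.
\end{equation}
Here $a=a_u\,du+a_v\,dv$ is independent of $\theta$, while $\Phi$ and $\Psi$ have mean zero and vanish near the ends of the sheet. On a $v$-sheet we exchange $u$ and $v$. Outside the sheets $\Phi=\Psi=0$, and the two forms of the ansatz agree.

We compute on a $u$-sheet, keeping $\theta$ as an independent variable, so that $\p_u$ is replaced by $\p_u+w^{-4}\p_\theta$. The identity \eqref{noether} is algebraic and remains valid. Let
\begin{gather*}
\nabla_u=\p_u+\ad a_u,\qquad \nabla_v=\p_v+\ad a_v,\qquad \cD=\p_\theta+w^4\nabla_u,\\
f=\p_ua_v-\p_va_u+[a_u,a_v].
\end{gather*}
Then $D_u=w^{-4}\cD$, $D_v=\nabla_v+w^4\ad\Psi$, $D_X=\p_X+w^2\ad\Phi$, and
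\begin{equation}\label{curv}
\begin{gathered}
F_{uv}=f+\cD\Psi,\qquad F_{Xu}=a_u'-w^{-2}\cD\Phi,\\
F_{Xv}=a_v'-w^2\nabla_v\Phi+w^4\Psi'+w^6[\Phi,\Psi].
\end{gathered}
\end{equation}
Insert these in \eqref{scaled}. Since $\cD\Phi$ and $\cD^2\Psi$ have mean zero, we find
\begin{align*}
\mean{\cY_u}&=a_u''-\mean{[\Phi,\p_\theta\Phi]}+w(\cdots),&
\mean{\cY_v}&=a_v''+w(\cdots),\\
w^2\widetilde\cY_X&=-2\p_\theta\nabla_v\Phi+w(\cdots),&
w^2\widetilde\cY_u&=\p_\theta^2\Psi-\p_\theta\Phi'+w(\cdots),
\end{align*}
where the dots contain no negative powers of $w$. The vanishing of these four quantities is thus a system
\begin{equation}\label{profile}
\begin{aligned}
a_u''&=\mean{[\Phi,\p_\theta\Phi]}+wP_1,&\qquad a_v''&=wP_2,\\
\nabla_v\Phi&=wP_3,&\Psi&=\p_\theta^{-1}\Phi'+wP_4.
\end{aligned}
\end{equation}
Each $P_k$ is a finite sum of terms of the following kind. One takes an iterated bracket of one or more of $a_u,a_v,\Phi,\Psi$ and their derivatives, with at most two derivatives in $(u,v)$ in total. One multiplies it by a nonnegative power of $w$ and possibly by $\omega$. Finally one takes the mean, or removes the mean and integrates in $\theta$. Every term of $P_3$ and $P_4$ contains $\Phi$ or $\Psi$.

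By the \emph{profile system} we mean \eqref{profile} on the $u$-sheets, its mirror image on the $v$-sheets, and their common form with $\Phi=\Psi=0$ elsewhere. When $w$ is treated as a formal variable, $\omega$ is replaced by its Taylor series, so that
\begin{equation}\label{taylor}
w\omega=\sum_{k\ge1}w^k\omega_kX^{k-1},\qquad \omega_k=\omega^{(k-1)}(x_0)/(k-1)!.
\end{equation}

\begin{prop}[Asymptotic solutions]\label{prop:wkb}
Let $R\le C\lambda^2$, and let a collection of sheets in $[1,R-1]$ be given. Let $\alpha,\beta=O_\sigma(1)$ be one-forms on $Q'$. Let $\Phi_0=O_\sigma(\lambda^3)$ be compactly supported in $X$ within the sheets, independent of $v$ on the $u$-sheets and of $u$ on the $v$-sheets, and such that $\Phi_0(\theta+\pi)=-\Phi_0(\theta)$. Impose the conditions
\begin{gather*}
a=\delta^4\alpha,\quad a'=\delta^4\beta\quad\text{at }X=0,\\
\Phi=\delta\Phi_0\quad\text{at $v=-2$ on the $u$-sheets and at $u=-2$ on the $v$-sheets}.
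\end{gather*}
\begin{itemize}
\item[(1)] On $Q'\times[0,R]$ the profile system has a unique formal solution
\[
\sum_{j\ge1,\,i\ge0}\delta^jw^i(a_{ji},\Phi_{ji},\Psi_{ji}).
\]
The supports in $X$ of $\Phi_{ji}$ and $\Psi_{ji}$ lie in that of $\Phi_0$, one has $a_{ji}=0$ for odd $j$, and
\begin{equation}\label{coef}
a_{ji},\,\Phi_{ji},\,\Psi_{ji}=O_\sigma(\lambda^{12(i+j)-6}).
\end{equation}
\item[(2)] Let $0<\delta\le\lambda^{-100}$. The series has an asymptotic sum, which defines a smooth connection $A$ by \eqref{ansatz}. If $\cY_X(A)|_{X=0}$ is negligible on $Q$, then $Y(A)$ is negligible on $Q\times[0,R]$.
\end{itemize}
\end{prop}

\begin{proof}
(1) We argue by induction on $m=i+j$. On a $u$-sheet, the third equation in \eqref{profile} expresses $\p_v\Phi_{ji}$ by coefficients of lower order. The first two equations do the same for $a_{ji}''$, and the fourth then gives $\Psi_{ji}$. The $v$-sheets are treated in the same way. This proves existence and uniqueness. Only $a$ is integrated in $X$, which gives the claim on supports. The problem is invariant under $(\delta,\theta)\mapsto(-\delta,\theta+\pi)$, so $a$ is even in $\delta$.

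The data are consistent with \eqref{coef}. The terms $[a_v,\Phi]$ and $[\Phi,\p_\theta\Phi]$ contribute $O_\sigma(\lambda^{12m-12})$ at order $m$. A term carrying $w^k$ with $k\ge1$ contributes
\[
O_\sigma(R^{k-1}\lambda^2\lambda^{12(m-k)-6})=O_\sigma(\lambda^{12m-16}).
\]
The integrations cost at most a factor $R^2\le C\lambda^4$, and \eqref{coef} follows.

(2) The term of index $(j,i)$ is $O_\sigma(\lambda^{-88(i+j)-6})$. As in Borel's lemma, we include it in the sum only for $\lambda\ge\lambda_{ji}$, where the $\lambda_{ji}$ grow fast enough. The sum then differs from its truncation to $i+j<N$ by $O_\sigma(\lambda^{-88N})$, for every $N$. Since $wR\le C\lambda^{-98}$, the series \eqref{taylor} is also asymptotic. Hence the sum satisfies the profile system up to negligible errors.

Thus on a $u$-sheet $\cY_u$, $\mean{\cY_v}$ and $\widetilde\cY_X$ are negligible. Since $A_u$ is independent of $\theta$, the mean of \eqref{noether} shows that $(\p_X+w\omega)\mean{\cY_X}$ is negligible there. The same holds on the $v$-sheets and outside the sheets. Integrating from $X=0$, we see that $\cY_X$ is negligible on $Q\times[0,R]$.

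On a $u$-sheet, \eqref{noether} now shows that $\cD\widetilde\cY_v$ is negligible over $Q$. In other words,
\[
\widetilde\cY_v=-w^4\p_\theta^{-1}\nabla_u\widetilde\cY_v+\text{negligible}.
\]
We have $\widetilde\cY_v=O_\sigma(1)$, and each use of this identity improves the bound by the factor $w^4\lambda$. So $\widetilde\cY_v$ is negligible, and by symmetry so is $\widetilde\cY_u$ on the $v$-sheets. Substituting $\theta=u/w^4$ or $\theta=v/w^4$ preserves negligibility.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

A \emph{collar} of size $\epsilon$ and type $\sigma$ is a connection $a=a_u\,du+a_v\,dv$, defined on the product of $Q$ and an $X$-interval of length one, such that $a=O_\sigma(\epsilon)$ and $Y(a)$ is negligible. The key result is that a collar can be continued to a smaller one. Components and derivatives in properties (3) and (4) refer to the coordinates $(u,v,x)$.

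\begin{prop}[Damping]\label{prop:damp}
Let $n\ge100$ be an integer and let $1/2\le\sigma<\sigma'<1$. Let $a^0$ be a collar of size $\lambda^{-4n}$ and type $\sigma$ on $0\le X\le1$. Then there are $3\le R\le C\lambda^2$ and a smooth connection $A$ on $Q\times\{0\le X\le R\}$ such that:
\begin{itemize}
\item[(1)] $Y(A)$ is negligible, and $A=a^0$ for $X\le1/3$.
\item[(2)] On $R-1\le X\le R$, $A$ is a collar of size $\lambda^{-4n-4}$ and type $\sigma'$.
\item[(3)] $|\p^\kappa A|\le C_\kappa\lambda^{-n+400|\kappa|}$ for all $\kappa$.
\item[(4)] For some $X_*\in[1,R-1]$, one has $|F_{xu}|\ge\lambda^{-n}$ at all points where $X=X_*$ and $\cos(u/w^4)=0$.
\end{itemize}
\end{prop}

We postpone the proof to Section \ref{sec:damp} and first derive the theorem. Call a bounded connection $A$ on $\R^3$ \emph{$(\lambda,n,\ell)$-admissible} if its Fourier transform is supported in the closed ball of radius $\lambda^{1/2}$, and
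\[
|Y(A)|\le\lambda^{-5n}\text{ in }\Omega,\qquad |A|\le\lambda^{-5n}\text{ in }\Omega\cap\{|x|\ge\ell\}.
\]

\begin{prop}[Inductive step]\label{prop:step}
For each integer $n\ge500$ there is a number $\lambda_n^*$ with the following property. Let $\lambda\ge\lambda_n^*$ and $0\le\ell\le1/2$, and let $A$ be $(\lambda,n,\ell)$-admissible with $\|A\|_{C^1}\le1$. Then there is a $(\lambda^{802},n+1,\ell+\lambda^{-1})$-admissible $A_+$ with
\[
\|A_+-A\|_{L^\infty}\le\lambda^{1-n}.
\]
Moreover, every point of $Q\times\{\ell\}$ lies within distance $\lambda^{-1}$ of a point of $\Omega$ at which $|F(A_+)|\ge\lambda^{-n}/2$.
\end{prop}

\begin{proof}
If $\lambda_n^*$ did not exist, there would be counterexamples along a sequence $\lambda\to\infty$. It is therefore enough to take any family $(A,\ell)$, indexed by $\lambda$, that satisfies the hypotheses, and to prove the conclusion for large $\lambda$.

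\step{Step 1. Passing to an exact solution.}
Let $\mu=\lambda^{1/2}$. Bernstein's inequality gives $|\p^\kappa A|+|\p^\kappa F|\le C_\kappa\mu^{|\kappa|}$ and $|\p^\kappa Y(A)|\le C_\kappa\mu^{|\kappa|+1}$. On the boxes $\Omega$ and $Q\times\{\ell\le\pm x\le1\}$ we use the interpolation inequality
\[
\|h\|_{C^k}\le C\|h\|_{C^0}^{1-k/m}\|h\|_{C^m}^{k/m}
\]
with $m$ large. It yields the bound $C_\kappa\lambda^{1-5n}\mu^{|\kappa|}$ for $\p^\kappa Y(A)$ in $\Omega$, and the same bound for $\p^\kappa A$ where $|x|\ge\ell$. By Proposition \ref{prop:corr} there is an exact solution $A^\sharp$ in $\Omega$ with
\[
|\p^\kappa(A^\sharp-A)|\le C_\kappa\lambda^{2-5n}\mu^{|\kappa|}.
\]
The same bound then holds for $\p^\kappa A^\sharp$ where $|x|\ge\ell$.

\step{Step 2. Removing the leak.}
Take $x_0=\ell+w$. Let $\chi(X)$ be a cutoff equal to $0$ for $X\le-2/3$ and to $1$ for $X\ge-1/3$. For $-1\le X\le1$, solve $U'=\chi UA^\sharp_X$ with $U=I$ at $X=-1$. The connection $(A^\sharp)^U$ agrees with $A^\sharp$ near $X=-1$ and is $O_{1/2}(\lambda^{3-5n})$. Its $X$-component vanishes for $X\ge0$. Thus on $[0,1]$ it is a collar of size $\lambda^{-4n}$ and type $1/2$.

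Put $n'=2000(n+1)$. Apply Proposition \ref{prop:damp} successively with the integers $n,n+1,\dots,n'-1$ and an increasing sequence of types. Each application starts from the final collar of the previous one, with $x_0$ shifted accordingly. By property (1), the pieces fit together smoothly. The last collar has size $\lambda^{-4n'}$. We multiply it by a cutoff in $X$ and continue by zero, which creates an error $O(w^{-2}\lambda^{-4n'})$ in $Y$. The whole construction occupies an $x$-interval of length at most $C\lambda^2w\le\lambda^{-1}/2$.

We do the same at $x=-\ell$. This is possible because the reflection $x\mapsto-x$ only replaces $\omega(x)$ by $-\omega(-x)$. We obtain a smooth connection $A^\flat$ on $\Omega$ that equals $A^\sharp$ for $|x|\le\ell$, vanishes for $|x|\ge\ell+\lambda^{-1}$, and satisfies
\[
|Y(A^\flat)|\le C\lambda^{200-4n'},\qquad |\p^\kappa(A^\flat-A)|\le C_\kappa\lambda^{-n+400|\kappa|}.
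\]

\step{Step 3. Smoothing.}
Let $Z$ be the extension of $A^\flat-A$ to $\R^3$. Let $\mathcal S$ be the Fourier multiplier with symbol $\phi(\xi/\lambda^{401})$, where $\phi$ is real, even, smooth, supported in the unit ball and equal to $1$ near $0$. Set $A_+=A+\mathcal SZ$. Then $\|A_+-A\|_{L^\infty}\le C\lambda^{-n}$, and for every $m$
\[
\|A_+-A^\flat\|_{C^2(\Omega)}\le C_m\lambda^{-401m}\|Z\|_{C^{m+2}}\le C_m\lambda^{800-m}.
\]
Since $4n'-200>802\cdot5(n+1)$, the connection $A_+$ is admissible as claimed. The lower bound for $F(A_+)$ follows from property (4) in the first application of Proposition \ref{prop:damp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $0<r_0<\min(1/2,1/(2T))$, and choose $\omega$ equal to $(d-2)/(r_0+x)$ for $|x|\le r_0/2$. Start from $A_0=0$, $\ell_0=0$, $n_0=500$ and a large $\lambda_0\ge\lambda^*_{500}$. Define
\[
\lambda_{k+1}=\lambda_k^{802},\qquad \ell_{k+1}=\ell_k+\lambda_k^{-1},\qquad
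n_{k+1}=\begin{cases}n_k+1&\text{if }\lambda_{k+1}\ge\lambda^*_{n_k+1},\\ n_k&\text{otherwise.}\end{cases}
\]
Then $\lambda_k\ge\lambda^*_{n_k}$ for all $k$, and $n_k\to\infty$. Also $\ell_k\to\ell\le2/\lambda_0$, and we take $\lambda_0$ so large that $\ell<\varepsilon r_0/2$.

Proposition \ref{prop:step} produces $(\lambda_k,n_k,\ell_k)$-admissible connections $A_k$. By Bernstein's inequality,
\begin{equation}\label{incr}
\|A_{k+1}-A_k\|_{C^m}\le C_m\lambda_k^{401m+1-n_k}.
\end{equation}
The case $m=1$ shows that $\|A_k\|_{C^1}\le1$ at every stage if $\lambda_0$ is large, so the induction continues. Since $n_k\to\infty$, the sequence converges in every $C^m$. Its limit $A$ satisfies $Y(A)=0$ in $\Omega$ and vanishes in $\Omega\cap\{|x|\ge\ell\}$.

By \eqref{incr} we have $\|A-A_{k+1}\|_{C^1}\le C\lambda_{k+1}^{402-n_k}\le\lambda_k^{-2n_k}$. So, for large $k$, the curvature $F(A)$ is nonzero at the points where $|F(A_{k+1})|\ge\lambda_k^{-n_k}/2$. These points accumulate at every point of $Q\times\{\ell\}$, which is therefore contained in $\supp F(A)$.

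Substituting $x=|z|-r_0$ and extending by zero, we obtain a smooth solution of \eqref{YM} on $Q\times\R^{d-1}$, supported in $r_0-\ell\le|z|\le r_0+\ell$. Finally, \eqref{YM} is invariant under dilations. Dilating by the factor $(r_0+\ell)^{-1}>T$ and restricting to $\mathcal O_T$ proves the theorem.
\end{proof}

\section{Damping by fourth order interactions}\label{sec:damp}

For a function $P(u,v)$ we write
\[
dP=\p_uP\,du+\p_vP\,dv,\qquad \star dP=\p_uP\,du-\p_vP\,dv.
\]
We will build blocks of sheets whose leading effect is to add a multiple of $\star dP$ to $a'$. Two such impulses, placed at different values of $X$, control both $a$ and $a'$. What remains is an exact form, which is removed by a gauge transformation.

\begin{proof}[Proof of Proposition \ref{prop:damp}]
Put $\delta=\lambda^{-n}$ and $K=4n$.

\step{Step 1. Decomposing the Cauchy data.}
Write $a^0=\delta^4\alpha$ and $(a^0)'=\delta^4\beta$ at $X=0$, and extend $\alpha,\beta=O_\sigma(1)$ to $Q'$. Since $\cY_X(a^0)$ is negligible, \eqref{scaled} gives
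\[
\p_u\beta_v+\p_v\beta_u=O_\sigma(\delta^4)\quad\text{on }Q.
\]
Define $\psi,\varphi,\gamma=O_\sigma(1)$ on $Q$ by
\begin{gather*}
\psi=\int_0^u\beta_u(\tau,v)\,d\tau-\int_0^v\beta_v(0,\tau)\,d\tau,\\
\gamma+\varphi=\int_0^u\alpha_u(\tau,v)\,d\tau,\qquad \gamma-\varphi=\int_0^v\alpha_v(u,\tau)\,d\tau.
\end{gather*}
Then
\begin{equation}\label{data}
\alpha=\star d\varphi+d\gamma,\qquad \beta=\star d\psi+O_\sigma(\delta^4)\quad\text{on }Q.
\end{equation}

Extend $\psi$ and $\varphi$ with support in the interior of $Q'$, and expand them in the basis
\[
P=G_k(u)G_l(v)T_r,\qquad G_k(\tau)=\sin\frac{k\pi(\tau+2)}4,\qquad k,l\ge1,\quad r=1,2,3.
\]
Integration by parts shows that the coefficients $\psi_P$ and $\varphi_P$ are $O((1+\lambda^{-\sigma}(k+l))^{-N})$ for every $N$. Let $\mathcal P$ be the set of basis elements with $k,l\le\lambda^{\sigma'}$. It has at most $3\lambda^2$ elements. Since $\sigma'>\sigma$,
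\begin{equation}\label{tails}
\psi-\sum_{P\in\mathcal P}\psi_PP\quad\text{and}\quad\varphi-\sum_{P\in\mathcal P}\varphi_PP\quad\text{are negligible.}
\end{equation}

\step{Step 2. Choice of the waves.}
Fix a real $s\in C_c^\infty((0,1))$ with $\int s^2=1$, and let $b_h=(-1)^h\binom Kh$ for $0\le h\le K$. Define $p$ and $q$ by
\[
p''(X)=\sum_{h=0}^Kb_hs^2(X-2h),\quad p=0\text{ for }X\le0,\qquad q(X)=p(X-2K+1).
\]
Since $\sum b_h=\sum hb_h=0$, both functions are supported in $[0,4K]$. We claim that
\begin{equation}\label{overlap}
\int p''q\,dX=\int pq''\,dX=1.
\end{equation}
Indeed, only the term $h=K$ of $p''$ meets the support of $q$, and $b_K=1$. On $[2K,2K+1]$ one has $q(X)=X-2K+1-\int\tau s^2(\tau)\,d\tau$. This gives the value of the first integral, and the second follows by integration by parts.

A \emph{cell} is specified by an integer position $X_0$, an element $P=G_k(u)G_l(v)T_r$ of $\mathcal P$, and a real amplitude $c=O(\lambda^2)$. For $0\le h\le K$, it has a $u$-sheet starting at $\xi=X_0+2h$, on which
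\begin{equation}\label{uwave}
\Phi_0=s(X-\xi)\big(\cos\theta\,T_{r+2}+c\,b_h\dot G_k(u)\sin\theta\,T_r\big),
\end{equation}
and a $v$-sheet starting at $\xi=X_0+2K-1+2h$, on which
\begin{equation}\label{vwave}
\Phi_0=s(X-\xi)\big(\cos\theta\,T_r+b_h\dot G_l(v)\sin\theta\,T_{r+1}\big).
\end{equation}
The dot denotes the derivative. These sheets are disjoint and lie in $[X_0,X_0+4K]$.

For each $P\in\mathcal P$ we use two adjacent cells, at positions $X_P$ and $X_P+4K$. Their amplitudes will be chosen in Step 5. All cells are placed side by side in $[1,R-1]$, where $R=2+8K|\mathcal P|\le C\lambda^2$. Since $\Phi_0=O_{\sigma'}(\lambda^3)$, Proposition \ref{prop:wkb} applies with type $\sigma'$. It gives a formal solution and a connection $A^1$. At $X=0$, the quantity $\cY_X$ depends only on the Cauchy data, so it equals $\cY_X(a^0)$ on $Q$. Hence $Y(A^1)$ is negligible on $Q\times[0,R]$.

\step{Step 3. The second order terms.}
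We show that
\begin{equation}\label{second}
a_{2i}=0\quad\text{for }X\ge R-1\text{ and }0\le i\le n.
\end{equation}
Write $\Phi_1=\sum_iw^i\Phi_{1i}$, and define $\Psi_1$ and $a_2$ similarly. The pair $(\Phi_1,\Psi_1)$ solves the linear part of the last two equations in \eqref{profile}, which has scalar coefficients. The series $a_2$ has zero Cauchy data at $X=0$ and solves
\begin{equation}\label{lin2}
a_2''+w\omega a_2'+w^2La_2=\mathcal B.
\end{equation}
Here $L$ is a differential operator in $(u,v)$ with constant coefficients, and $\mathcal B$ is a sum of means of brackets of two factors, each linear in $(\Phi_1,\Psi_1)$. Since $\mathcal B$ is supported in the sheets, $a_2$ is the sum of the responses to the individual sheets.

Consider the $u$-sheets of one cell. By \eqref{uwave}, on the sheet of index $h$ each factor in $\mathcal B$ has the form $f_1T_{r+2}+b_hf_2T_r$. The scalar functions $f_1,f_2$ depend on $h$ only through $\xi$. Brackets of equal colours vanish, so the response to this sheet is $b_h\mathbf a(\xi)$, where $\mathbf a(\xi)=\sum_iw^i\mathbf a_i(\xi)$ does not otherwise depend on $h$.

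Substitute $X=\xi+X_1$ in \eqref{taylor}. By induction on $i$, the coefficients of $w^i$ in $\Phi_1$, $\Psi_1$ and $\mathbf a$ are polynomials in $\xi$ of degree at most $i$, whose coefficients are functions of $(u,v,X_1,\theta)$. For $X_1\ge1$ the right hand side of \eqref{lin2} vanishes. A second induction shows that $\mathbf a_i$ is there a polynomial in $X_1$ of degree at most $2i+1$. Hence, for fixed $X$ and $\xi\le X-1$, the function $\mathbf a_i(\xi)$ is a polynomial in $\xi$ of degree at most $3i+1$.

The sum $\sum_hb_h\mathbf a_i(X_0+2h)$ is a finite difference of order $K$. If $i\le n$ then $3i+1<K$, so this sum vanishes to the right of the cell. The same argument applies to the $v$-sheets, and \eqref{second} follows.

\step{Step 4. The fourth order term.}
We now take the part of the formal solution of order $w^0$. Let $\rho_u=\mean{[\Phi,\p_\theta\Phi]}$ on the $u$-sheets and $\rho_u=0$ elsewhere, and define $\rho_v$ likewise. Since $\nabla_u$ and $\nabla_v$ are derivations that commute with $\p_\theta$, the system \eqref{profile} gives, at order $w^0$,
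\begin{equation}\label{dust}
a_u''=\rho_u,\qquad a_v''=\rho_v,\qquad \nabla_v\rho_u=0,\qquad \nabla_u\rho_v=0.
\end{equation}
Consider one cell, and evaluate $p,q$ at $X-X_0$. By \eqref{uwave} and \eqref{vwave}, the coefficients of $\delta^2$ in the currents are
\[
\rho_u^{(2)}=c\,p''\dot G_k(u)T_{r+1},\qquad \rho_v^{(2)}=q''\dot G_l(v)T_{r+2}.
\]
Since $p$ and $q$ have compact support, the other cells do not contribute to $a_{20}$ in this cell, and
\[
a_{20}=c\,p\,\dot G_k(u)T_{r+1}\,du+q\,\dot G_l(v)T_{r+2}\,dv.
\]
By \eqref{dust}, the coefficients of $\delta^4$ satisfy
\begin{align*}
\p_v\rho_u^{(4)}&=-[(a_{20})_v,\rho_u^{(2)}]=c\,p''q\,\dot G_k(u)\dot G_l(v)T_r,\\
\p_u\rho_v^{(4)}&=-[(a_{20})_u,\rho_v^{(2)}]=-c\,pq''\,\dot G_k(u)\dot G_l(v)T_r.
\end{align*}
They vanish at $v=-2$ and at $u=-2$, respectively, and $G_k(-2)=G_l(-2)=0$. Therefore
\[
\rho_u^{(4)}=c\,p''q\,\p_uP,\qquad \rho_v^{(4)}=-c\,pq''\,\p_vP.
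\]
Define the constants $m_\pm=\frac12\int X\,(pq''\pm p''q)(X)\,dX$. Integrating twice in $X$ and using \eqref{overlap}, we obtain for $X\ge R-1$
\begin{equation}\label{fourth}
a_{40}=\alpha+X\beta+\sum_{\text{cells}}c\,\big((X-X_0-m_+)\star dP+m_-\,dP\big).
\end{equation}

\step{Step 5. Choice of the amplitudes.}
For $P\in\mathcal P$, choose the amplitudes $c_P$ and $c_P^*$ of its two cells so that
\[
c_P+c_P^*=-\psi_P,\qquad c_P(X_P+m_+)+c_P^*(X_P+4K+m_+)=\varphi_P.
\]
This system has determinant $4K$. Its solution is $O(R)=O(\lambda^2)$, as required in Step 2. Put $\gamma_1=\gamma-m_-\psi$. Then \eqref{data}, \eqref{tails} and \eqref{fourth} give
\[
a_{40}=d\gamma_1+O_{\sigma'}(\lambda^2\delta^4)\quad\text{on }Q\times[R-1,R].
\]

We estimate the other terms of $a$ on this set by \eqref{coef}. Those with odd $j$ vanish. By \eqref{second}, those with $j=2$ are $O_{\sigma'}(\delta^2\lambda^{18-88n})$. Those with $j=4$ and $i\ge1$ are $O_{\sigma'}(\delta^4\lambda^{-46})$, and those with $j\ge6$ are $O_{\sigma'}(\delta^6\lambda^{66})$. There are no sheets in $[R-1,R]$, so
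\begin{equation}\label{out}
A^1=\delta^4d\gamma_1+O_{\sigma'}(\delta^4\lambda^{-46})\quad\text{on }Q\times[R-1,R].
\end{equation}

\step{Step 6. Gluing and the gauge transformation.}
On $Q\times[0,1]$, the connections $A^1$ and $a^0$ have no $X$-component and have the same Cauchy data at $X=0$. By \eqref{scaled}, their difference $e=O_{\sigma'}(1)$ satisfies
\[
e''=-w\omega e'+w^2L_1e+\text{negligible},
\]
where the linear operator $L_1$ maps $O_{\sigma'}(\epsilon)$ to $O_{\sigma'}(\lambda^2\epsilon)$. Integrating from $X=0$ improves any polynomial bound for $e$ by the factor $w$. Hence $e$ is negligible. Using a cutoff, we obtain a connection $A^2$ that equals $a^0$ for $X\le1/3$ and equals $A^1$ for $X\ge2/3$, and $Y(A^2)$ is negligible.

Let $\chi_1(X)$ be a cutoff equal to $0$ for $X\le2/3$ and to $1$ for $X\ge1$. Set
\[
A=(A^2)^U,\qquad U=\exp(\delta^4\chi_1\gamma_1).
\]
Property (1) is clear. On $[R-1,R]$ the function $U$ is independent of $X$, and
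\[
A=A^1-\delta^4d\gamma_1+O_{\sigma'}(\lambda\delta^8).
\]
Thus (2) follows from \eqref{out}.

By \eqref{coef} we have $a=O_{\sigma'}(\delta^2\lambda^{18})$ and $\Phi,\Psi=O_{\sigma'}(\delta\lambda^6)$. The $x$-component of $A^1$ is $w\Phi$, and the gauge transformation contributes $O(w^{-1}\delta^4)$. So all components of $A$ are $O(\delta)$. Each derivative in $(u,v,x)$ costs at most $w^{-4}=\lambda^{400}$, which proves (3).

Finally, on a $u$-sheet we have $\Phi=\delta\Phi_0+O_{\sigma'}(\delta\lambda^{-82})$. Choose $X_*$ in this sheet with $|s(X_*-\xi)|\ge1$. Where $X=X_*$ and $\cos\theta=0$, \eqref{uwave} gives $|\p_\theta\Phi_0|\ge1$. By \eqref{curv}, at such points
\[
|F_{xu}|=w^{-1}|F_{Xu}|\ge\tfrac12w^{-3}\delta\ge\delta.
\]
This norm is gauge invariant, so (4) holds.
\end{proof}

\section{Unique continuation and timelike tubes}\label{sec:ucp}

\begin{proof}[Proof of Theorem \ref{thm:dich}]
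If $\g$ is abelian, the components of $F$ solve the free wave equation, and (1) follows from Holmgren's theorem. If $d=1$, then \eqref{YM} says that the only component of $F$ is covariantly constant. Its length is then locally constant, and (1) holds.

Suppose that $d\ge2$ and that $\g$ is nonabelian. After a Poincar\'e transformation we may assume that $S=\{z_1=1\}$ and that $p$ is the point with $t=y=0$ and $z=(1,0,\dots,0)$. The solution in Theorem \ref{thm:main} vanishes for $z_1\ge1$, and $p\in\supp F$. Thus (1) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tube}]
We use the theorem of Eardley and Moncrief \cite{EM82}: data $(a,e)$ for $(A_i,F_{ti})$ on $\R^3$ that lie in all Sobolev spaces $H^s$ and satisfy the constraint $\p_ie_i+[a_i,e_i]=0$ generate a global smooth finite energy solution of \eqref{YM} in the gauge $A_t=0$.

Take the solution of Theorem \ref{thm:main} with $d=3$ and $T=20$. Put it in the gauge $A_t=0$, and let $(a,e)$ be its data at $t=0$. Write $\mathbf x=(y,z)$ and $r=|\mathbf x|$. Let $\chi\in C_c^\infty(\{r<10\})$ be equal to $1$ for $r\le9$, and set
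\[
\hat a=\chi a,\qquad \hat e=\chi e+\varrho\,\mathbf x/r.
\]
Here $\varrho$ vanishes for $r\le9$ and solves the ordinary differential equation
\[
\p_r\varrho+\frac2r\varrho+[\hat a_r,\varrho]=-\p_i(\chi e_i)-[\chi a_i,\chi e_i].
\]
The right hand side is supported in $9\le r\le10$. Hence $\varrho$ is smooth, and it is homogeneous of degree $-2$ for $r\ge10$. The data $(\hat a,\hat e)$ satisfy the constraint and lie in all $H^s$, so they generate a global solution.

In the gauge $A_t=0$, the pair $(A,F)$ solves a symmetric hyperbolic system with propagation speed at most one. The global solution therefore agrees with the original one in $\{|t|+r<9\}$. It is flat near the segment $\{|t|\le3,\ y=0,\ z=(2,0)\}$. The point with $t=y=0$ and $z=(1,0)$ lies in the open causal diamond of this segment, and it belongs to $\supp F$.
\end{proof}

\end{document}
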